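\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\He}{\mathbb{H}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calQ}{\mathcal{Q}}
\newcommand{\Hd}{\dim_{\mathbb{H}}}
\newcommand{\Leb}{\mathrm{Leb}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\dist}{\operatorname{dist}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\title[Vertical projections]{Vertical projections in the Heisenberg group \\ via polynomial bisection and point-plane incidences}
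\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short, self-contained proof that the vertical projections $\pi_{e}$ in the first Heisenberg group satisfy
$$\Hd \pi_{e}(K) \geq \min\{\Hd K,3\}$$
for every Borel set $K \subset \He$ and almost every $e \in S^{1}$. The cases $\Hd K \in [0,2] \cup \{3\}$ are a theorem of F\"assler and Orponen. One argument treats all dimensions at once, so it also settles the remaining range $\Hd K \in (2,3)$ of a conjecture of Balogh, Durand-Cartagena, F\"assler, Mattila, and Tyson.

The only results used are Frostman's lemma, the polynomial ham sandwich theorem, and Plancherel's theorem. Along the way we give a short proof of a Wolff-type Kakeya estimate for parabolas.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Each direction $e \in S^{1}$ splits the first Heisenberg group $\He = \C \times \R$ into a product $\W_{e} \cdot \mathbb{L}_{e}$, where $\mathbb{L}_{e} = \R e \times \{0\}$ is a horizontal line and $\W_{e} = e^{\perp}$ is a vertical plane. The \emph{vertical projection} $\pi_{e} \colon \He \to \W_{e}$ sends a point to its first factor. We write $\Hd$ for Hausdorff dimension in the Kor\'anyi metric $d_{\He}$, so that $\Hd \He = 4$ and $\Hd \W_{e} = 3$. Formulae are given in Section \ref{s:prelim}.

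In Euclidean space, almost every orthogonal projection of a Borel set has the largest possible dimension, by the theorems of Marstrand \cite{Mar} and Mattila \cite{Mat}. Balogh, Durand-Cartagena, F\"assler, Mattila, and Tyson \cite[Conjecture 1.5]{BDFMT} predicted the corresponding lower bound for the maps $\pi_{e}$, and proved it for $\Hd K \leq 1$. After partial results in \cite{FH,Har20,Har22}, F\"assler and Orponen \cite{FO} proved it for $\Hd K \in [0,2] \cup \{3\}$. Their proof has two separate parts. The range $[0,2]$ rests on the Kakeya estimate for cinematic functions of Pramanik, Yang, and Zahl \cite{PYZ}. The value $3$ rests on a point-line duality and an inequality for plates due to Guth, Wang, and Zhang \cite{GWZ}. Harris \cite{Har23} later combined the duality with the endpoint trilinear Kakeya inequality to show that the projections have positive area when $\Hd K > 3$. For $\Hd K \in (2,3)$, he used local smoothing to obtain the predicted bound for the packing dimension of the projections, and a weaker bound for their Hausdorff dimension \cite{Har24}.

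The purpose of this paper is to prove the theorem of F\"assler and Orponen without any of these tools. The argument makes no distinction between dimensions, and gives the following.

\begin{thm}\label{main} If $K \subset \He$ is a Borel set, then $\Hd \pi_{e}(K) \geq \min\{\Hd K,3\}$ for $\mathcal{H}^{1}$ almost every $e \in S^{1}$. \end{thm}

To our knowledge, the cases $\Hd K \in (2,3)$ are new. Theorem \ref{main} follows from two estimates, both proved here in full. The first concerns the space $\calP$ of real polynomials of degree at most $2$. We identify $\calP$ with $\R^{3}$ through the coefficients, and let $\|f\|$ be the largest modulus of a coefficient of $f$.

\begin{thm}\label{parabolas} Let $\epsilon = 2^{-J}$, where $J \geq 1$ is an integer. Let $\nu$ be a Borel measure on $\calP$ whose support has diameter at most $1$, and assume that $\nu(B) \leq r$ for every dyadic cube $B$ of side $r \in [\epsilon,1]$. Call $(f,a) \in \calP \times [-1,1]$ \emph{$M$-crowded} if
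\[ \nu\{g \in \calP : |g(a) - f(a)| \leq \epsilon/2\} \geq M\epsilon. \]
Then, for every $M > 0$, the $M$-crowded pairs have $(\nu \times \Leb)$-measure $\lesssim J^{4}M^{-1/2}\nu(\calP)$. \end{thm}

For the second estimate, write points of $\He$ as $p = (z_{p},t_{p})$, and let $\tau(p,q)$ be the vertical coordinate of $q^{-1} \cdot p$. Thus $\tau(p,q) = 0$ means that $p$ lies on the horizontal plane through $q$. An \emph{$s$-Frostman measure} is a compactly supported Borel measure $\mu$ on $\He$ with $\mu(B_{\He}(p,r)) \leq r^{s}$ for all $p \in \He$ and $r > 0$.

\begin{thm}\label{planes} Let $0 < s < 3$, and let $\mu$ be an $s$-Frostman measure. Then, for all $r,h > 0$,
\[ (\mu \times \mu)\{(p,q) : |z_{p} - z_{q}| \leq r, \, |\tau(p,q)| \leq h\} \lesssim_{s} (r^{4 - s}h^{s - 2} + r^{s - 2}h)\,\mu(\He). \]
\end{thm}

\subsection{Sharpness and scope of the results} Theorem \ref{main} is sharp for every value of $\Hd K$, by the examples in \cite[Section 1.1]{FO}. A Euclidean $r$-disc in $\W_{e}$ is covered by $O(1/r)$ Kor\'anyi $r$-balls when $r \leq 1$. Hence Theorem \ref{main} also contains the almost sure lower bound $\min\{\Hd K - 1,2\}$ from \cite{FO} for the Euclidean dimension of $\pi_{e}(K)$. We do not reprove the supplementary exceptional set estimate in \cite{FO}, or the positive area theorem in \cite{Har23}.

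\subsection{Proof outline for Theorem \ref{main}} Let $\mu$ be an $s$-Frostman measure on $K$, with $s < 3$. We show that for most $p$ and $e$, the points $q$ with $d_{\He}(\pi_{e}(p),\pi_{e}(q)) \leq \delta$ have measure at most about $\delta^{s}$. The vertical coordinates of the projections of such $p$ and $q$ agree up to $\delta^{2}$. We consider two cases.

Suppose first that $|z_{p} - z_{q}| \gg \delta$. After a localisation, the two vertical coordinates then cross transversally as $e$ varies, so they agree only on a set of directions of length $\lesssim \delta^{2}/|z_{p} - z_{q}|$. Also $|\tau(p,q)| \lesssim \delta$, so Theorem \ref{planes} counts these pairs.

Suppose next that $|z_{p} - z_{q}| \lesssim \delta$. Now we use only the vertical coordinate of $\pi_{e}(p)$, which is, up to a harmless factor, a quadratic polynomial in the slope of $e$. On a vertical column of width $\delta$, the measure $\delta^{2 - s}\mu$ satisfies a one-dimensional Euclidean ball condition down to scale $\delta^{2}$, whatever the value of $s$. This is the hypothesis of Theorem \ref{parabolas}.

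\subsection{Sources of the ideas} The use of the vertical coordinate of $\pi_{e}$ as a restricted projection comes from \cite{FO}, and the link between restricted projections and tangencies of curves from \cite{KOV}. Transversality in $e$ underlies \cite{BDFMT,FH}, and the smallness of $\tau(p,q)$ is exploited in \cite{Har20}. The closest precedent for the overall scheme is \cite{Har24}, which also combines estimates for the vertical coordinate with a bound at a Euclidean scale.

Only the proof of Theorem \ref{parabolas} is new. The estimate goes back to Wolff's work on circles \cite{W97,W00}, and with $\epsilon^{-o(1)}$ in place of $J^{4}$ it is essentially contained in \cite{PYZ,Zahl}. Lifting a graph to the space curve $(a,f(a),f'(a))$, so that the polynomial method yields the exponent $3/2$, is an idea from \cite{ESZ}. Zahl \cite{Zahl} adapted it to approximate tangencies, using induction, polynomial partitioning, and a structure theorem for semi-algebraic sets. We instead bisect once and count zeros along translates of each curve, as Guth \cite{Guth} does for straight tubes. What makes this possible is Lemma \ref{l:arcs}, a simple relative of the Poincar\'e inequality for H\"ormander vector fields \cite{Jer}. Random sampling, which Wolff also used, and the broad-narrow reduction (compare \cite{BG}) are standard.

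At unit scale, Theorem \ref{planes} is a form of the known incidence bound that comes from the $L^{2}$ smoothing of the Radon transform \cite{EIT,PST}. We prove it by a high-low argument in the manner of \cite{GSW}.

\section{Preliminaries on the Heisenberg group}\label{s:prelim}

For $z = x + iy$ and $\zeta = x' + iy'$, let $\omega(z,\zeta) = xy' - yx'$. The group law of $\He$ is
\[ (z,t) \cdot (\zeta,t') = (z + \zeta,\, t + t' + \tfrac{1}{2}\omega(z,\zeta)). \]
Therefore
\[ \tau(p,q) = t_{p} - t_{q} + \tfrac{1}{2}\omega(z_{p},z_{q}), \qquad d_{\He}(p,q) = \big(|z_{p} - z_{q}|^{4} + 16\,\tau(p,q)^{2}\big)^{1/4}. \]
Left translations and rotations about the $t$-axis preserve $|z_{p} - z_{q}|$ and $\tau(p,q)$. The dilation $(z,t) \mapsto (rz,r^{2}t)$ multiplies them by $r$ and $r^{2}$, respectively.

For $e = e^{i\theta}$ we write $\pi_{\theta} = \pi_{e}$. Define real functions $u_{p},v_{p},\rho_{p}$ of $\theta$ by
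\[ u_{p} + iv_{p} = e^{-i\theta}z_{p}, \qquad \rho_{p} = t_{p} + \tfrac{1}{2}u_{p}v_{p}. \]
Then $\pi_{\theta}(p) = (ie^{i\theta}v_{p},\rho_{p})$, so
\begin{equation}\label{close} d_{\He}(\pi_{\theta}(p),\pi_{\theta}(q)) \leq \delta \quad \Longrightarrow \quad |v_{p} - v_{q}| \leq \delta \ \text{ and } \ |\rho_{p} - \rho_{q}| \leq \delta^{2}/4. \end{equation}
Since $\omega(z_{p},z_{q}) = u_{p}v_{q} - v_{p}u_{q}$, $\partial_{\theta}u_{p} = v_{p}$, and $\partial_{\theta}v_{p} = -u_{p}$, we have
\begin{align} \tau(p,q) &= \rho_{p} - \rho_{q} - \tfrac{1}{2}(u_{p} + u_{q})(v_{p} - v_{q}), \label{tauId} \\
2\,\partial_{\theta}(\rho_{p} - \rho_{q}) &= (v_{p} + v_{q})(v_{p} - v_{q}) - (u_{p} + u_{q})(u_{p} - u_{q}). \label{derId} \end{align}
Moreover, if $p = (x + iy,t)$ and $a = \tan \theta$, then
\begin{equation}\label{fp} (1 + a^{2})\rho_{p}(\theta) = (t + \tfrac{1}{2}xy) + \tfrac{1}{2}(y^{2} - x^{2})a + (t - \tfrac{1}{2}xy)a^{2} =: f_{p}(a). \end{equation}

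We use Frostman's lemma in the following form \cite{How}: if $K \subset \He$ is Borel and $0 < s < \Hd K$, then there is a non-zero $s$-Frostman measure supported in $K$. Every $s$-Frostman measure with $s \leq 3$ satisfies
\begin{equation}\label{cyl} \mu\{q : |z_{p} - z_{q}| \leq r, \, |\tau(p,q)| \leq h\} \lesssim r^{s}(1 + h/r^{2}), \qquad p \in \He, \ r,h > 0, \end{equation}
because this set is covered by $O(1 + h/r^{2})$ of the balls $B_{\He}(p \cdot (0,kr^{2}),2r)$, $k \in \Z$.

We write $|A|$ or $\Leb(A)$ for Lebesgue measure, and $\# A$ for cardinality. If an interval $I$ is a union of $O(1)$ intervals on which $G \in C^{1}(I)$ is monotone, then a change of variables gives
\begin{equation}\label{sublevel} |\{a \in I : |G(a)| \leq \epsilon, \, |G'(a)| \geq \sigma\}| \lesssim \epsilon/\sigma. \end{equation}

\section{Proof of Theorem \ref{parabolas}}\label{s:parabolas}

All implicit constants in this section are absolute. We first count tangencies between two separated families of parabolas. We then convert the count into an area estimate, and finally remove the separation.

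\subsection{Counting tangencies by polynomial bisection} A polynomial \emph{bisects} a bounded open set $U \subset \R^{3}$ if it is positive on half of $U$ and negative on half of $U$, by volume. The polynomial ham sandwich theorem of Stone and Tukey \cite{ST} (see also \cite{Guth}) reads as follows.

\begin{thm}\label{ham} Any $m \geq 1$ bounded open subsets of $\R^{3}$ are simultaneously bisected by a non-zero polynomial of degree $\lesssim m^{1/3}$. \end{thm}

For $f \in \calP$ and $w \in \R^{2}$, consider the translated lift
\[ \Lambda_{f}(w) = \{(a,\gamma_{f}(a) + w) : |a| \leq 1\} \subset \R^{3}, \qquad \gamma_{f} = (f,f'). \]
The next lemma says that a surface bisecting the unit cube cannot avoid most translates of two different lifts.

\begin{lemma}\label{l:arcs} There is an absolute constant $L$ with the following property. Let $f,g \in \calP$ satisfy $\|f\|,\|g\| \leq 10$ and $|f'' - g''| \geq \tfrac{1}{2}$, and let $P$ be a polynomial bisecting $(-1,1)^{3}$. Let $Z$ be the set of $w \in W := [-L,L]^{2}$ such that $P$ has a zero on $\Lambda_{f}(w) \cup \Lambda_{g}(w)$. Then $|Z| \gtrsim 1$. \end{lemma}

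\begin{proof} Let $S(w)$ be the sign of $P(0,\gamma_{f}(0) + w)$, and let $\Gamma = \gamma_{f} - \gamma_{g}$. For $a,b \in [-1,1]$, the arc $\Lambda_{g}(w + \Gamma(a))$ meets $\Lambda_{f}(w)$ at parameter $a$, and it meets $\Lambda_{f}(w + \Gamma(a) - \Gamma(b))$ at parameter $b$. Consequently
\begin{equation}\label{step} S(w) = S(w + \Gamma(a) - \Gamma(b)) \end{equation}
whenever the points $w$, $w + \Gamma(a)$, and $w + \Gamma(a) - \Gamma(b)$ all lie in $W \setminus Z$.

Call the vectors $\Gamma(a) - \Gamma(b)$ \emph{steps}. Steps have bounded length, and the negative of a step is a step. Let $\kappa$ be the constant $f'' - g''$. The step $\Gamma(a) - \Gamma(0)$ has second coordinate $\kappa a$, and
\[ [\Gamma(a) - \Gamma(0)] + [\Gamma(-a) - \Gamma(0)] = (\kappa a^{2},0). \]
Since $|\kappa| \geq \tfrac{1}{2}$, every $\xi \in [-62,62]^{2}$ is a sum of $O(1)$ steps: match the second coordinate first, and then correct the first. Let $W_{0} = [-31,31]^{2}$, and take $L$ so large that the resulting chains from $w \in W_{0}$ to $w + \xi$, including the middle points $w + \Gamma(a)$ of each step, stay in $W$. For fixed $\xi$, repeated use of \eqref{step} shows that $S(w) = S(w + \xi)$ for all $w \in W_{0}$ outside $O(1)$ translates of $Z$. Hence the sets $W_{\pm} = \{w \in W_{0} : S(w) = \pm 1\}$ satisfy
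\begin{equation}\label{product} |W_{+}||W_{-}| = \int_{[-62,62]^{2}} |W_{+} \cap (W_{-} - \xi)| \, d\xi \lesssim |Z|. \end{equation}

On the other hand, every point of $(-1,1)^{3}$ has the form $(a,\gamma_{f}(a) + w)$ with $w \in W_{0}$. If $\pm P > 0$ at this point, then $w \in W_{\pm} \cup Z$. Each sign occupies volume $4$, so $4 \leq 2(|W_{\pm}| + |Z|)$ by Fubini's theorem. Thus either $|Z| \geq 1$, or $|W_{+}|,|W_{-}| \geq 1$ and \eqref{product} applies. \end{proof}

\begin{definition} Two sets $\calF_{1},\calF_{2} \subset \{f \in \calP : \|f\| \leq 2\}$ are \emph{separated} if $\|f - g\| \geq 1$ for all $f \in \calF_{1}$ and $g \in \calF_{2}$. For $\sigma > 0$, a \emph{$\sigma$-cell} is a triple $Q = (a_{0},y_{0},y_{1}) \in \sigma\Z \times \sigma^{2}\Z \times \sigma\Z$ with $|a_{0}| \leq 1$. We write $I_{Q} = [a_{0} - \sigma,a_{0} + \sigma]$, and say that $f \in \calP$ \emph{touches} $Q$ if
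\[ |f(a_{0}) - y_{0}| \leq 10\sigma^{2} \quad \text{and} \quad |f'(a_{0}) - y_{1}| \leq 10\sigma. \]
\end{definition}

\begin{proposition}\label{p:tangency} Let $\sigma > 0$, and let $\calF_{1},\calF_{2}$ be separated sets with at most $n$ elements each. Let $\calQ$ be the set of $\sigma$-cells touched both by a member of $\calF_{1}$ and by a member of $\calF_{2}$. Then $\#\calQ \lesssim n^{3/2}$. \end{proposition}

\begin{proof} If $\sigma > 1/80$, only $O(1)$ cells are touched by polynomials of norm at most $2$. So assume that $\sigma \leq 1/80$ and $\calQ \neq \emptyset$. If $f \in \calF_{1}$ and $g \in \calF_{2}$ touch the same cell, then Taylor expansion at $a_{0}$ gives
\[ 1 \leq \|f - g\| \leq 20\sigma^{2} + 20\sigma + |f'' - g''|, \]
so $|f'' - g''| \geq \tfrac{1}{2}$.

To each $Q = (a_{0},y_{0},y_{1}) \in \calQ$ associate the affine map
\[ T_{Q}(a,y,y') = (a_{0} + \sigma a, \ y_{0} + \sigma y_{1}a + \sigma^{2}y, \ y_{1} + \sigma y'). \]
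By Theorem \ref{ham}, a non-zero polynomial $P$ of degree $D \lesssim (\#\calQ)^{1/3}$ bisects all the sets $T_{Q}((-1,1)^{3})$. For $f \in \calP$ and $w \in W$, let
\[ P_{f,w}(a) = P(a, \ f(a) + \sigma^{2}w_{1}, \ f'(a) + \sigma w_{2}), \]
and let $Z(f,Q)$ be the set of $w \in W$ for which $P_{f,w}$ has a zero in $I_{Q}$. The zero set of $P$ has no volume, so for almost every $w$ the polynomial $P_{f,w}$ is non-zero and has at most $2D$ roots. Each root lies in $I_{Q}$ for only $O(1)$ cells $Q$ touched by $f$. Integrating over $w \in W$, we obtain
\begin{equation}\label{zeros} \sum_{Q \in \calQ \,:\, f \text{ touches } Q} |Z(f,Q)| \lesssim D, \qquad f \in \calF_{1} \cup \calF_{2}. \end{equation}

Now fix $Q \in \calQ$, touched by $f \in \calF_{1}$ and $g \in \calF_{2}$. Put
\[ \tilde{f}(a) = \sigma^{-2}\big(f(a_{0} + \sigma a) - y_{0} - \sigma y_{1}a\big). \]
Then $\|\tilde{f}\| \leq 10$, $\tilde{f}'' = f''$, and $(P \circ T_{Q})(a,\gamma_{\tilde{f}}(a) + w) = P_{f,w}(a_{0} + \sigma a)$. The same holds for $g$. Lemma \ref{l:arcs}, applied to $\tilde{f}$, $\tilde{g}$, and $P \circ T_{Q}$, gives $|Z(f,Q)| + |Z(g,Q)| \gtrsim 1$. Summing over $Q$ and using \eqref{zeros}, we find $\#\calQ \lesssim nD \lesssim n(\#\calQ)^{1/3}$, as required. \end{proof}

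\begin{cor}\label{c:weights} Let $\nu_{1},\nu_{2}$ be probability measures on separated Borel sets $\calF_{1},\calF_{2}$, and let $m_{i}(Q) = \nu_{i}\{f : f \text{ touches } Q\}$. Then, for all $\sigma,N > 0$,
\[ \sum_{\sigma\text{-cells } Q} \min\{1,Nm_{1}(Q)\}\min\{1,Nm_{2}(Q)\} \lesssim N^{3/2}. \]
\end{cor}

\begin{proof} For $N \geq 1$, draw $n = \lceil N \rceil$ independent samples from each measure. Some sample from $\nu_{i}$ touches $Q$ with probability $1 - (1 - m_{i}(Q))^{n} \gtrsim \min\{1,Nm_{i}(Q)\}$. Now take expectations in Proposition \ref{p:tangency}. For $N < 1$, the sum is $N^{2}$ times the sum for $N = 1$. \end{proof}

\subsection{From tangencies to areas} Given $\epsilon > 0$, we say that $f \in \calP$ \emph{passes through} $x = (a,y) \in [-1,1] \times \R$ if $|f(a) - y| \leq \epsilon$.

\begin{proposition}\label{p:area} Let $\nu_{1},\nu_{2}$ be as in Corollary \ref{c:weights}, let $0 < \epsilon \leq 1$, and let $\lambda > 0$. Let $E$ be the set of $x \in [-1,1] \times \R$ such that $\nu_{i}\{f : f \text{ passes through } x\} \geq \lambda$ for both $i = 1,2$. Then
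\[ |E| \lesssim \log(2/\epsilon)\,(\epsilon/\lambda)^{3/2}. \]
\end{proposition}

\begin{proof} Suppose that $f \in \calF_{1}$ and $g \in \calF_{2}$ both pass through $x = (a,y)$. Let $\sigma$ be the least number of the form $2^{k}\sqrt{\epsilon}$, $k = 0,1,2,\ldots$, with $|f'(a) - g'(a)| \leq \sigma$. Since $\sigma \leq 24$, only $O(\log(2/\epsilon))$ values of $\sigma$ occur. Round $a$ towards zero to get $a_{0} \in \sigma\Z$, and round $f(a_{0})$ and $f'(a_{0})$ down to get $y_{0} \in \sigma^{2}\Z$ and $y_{1} \in \sigma\Z$. We \emph{assign} the triple $(x,f,g)$ to the $\sigma$-cell $Q = (a_{0},y_{0},y_{1})$. Cells with different $\sigma$ are regarded as distinct.

As $\epsilon \leq \sigma^{2}$ and $|f''|,|g''| \leq 4$, Taylor's formula gives $|(f - g)(a_{0})| \leq 7\sigma^{2}$ and $|(f - g)'(a_{0})| \leq 9\sigma$. So both $f$ and $g$ touch $Q$. We record three area bounds for a fixed $\sigma$-cell $Q$.
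\begin{enumerate}
\item The points $x$ occurring in triples assigned to $Q$ satisfy $a \in I_{Q}$ and $|y - y_{0} - y_{1}(a - a_{0})| \leq 5\sigma^{2}$. They fill an area $\lesssim \sigma^{3}$.
\item The points $x$ with $a \in I_{Q}$ through which a given polynomial passes fill an area $\lesssim \epsilon\sigma$.
\item For given $f$ and $g$, the points $x$ with $(x,f,g)$ assigned to $Q$ fill an area $\lesssim \epsilon^{2}/\sigma$. If $\sigma = \sqrt{\epsilon}$, this is (2). Otherwise $|(f - g)(a)| \leq 2\epsilon$ and $|(f - g)'(a)| > \sigma/2$, and \eqref{sublevel} applies.
\end{enumerate}

For $x \in E$, choose $f$ and $g$ independently according to $\nu_{1}$ and $\nu_{2}$, each conditioned to pass through $x$. Let $\phi_{Q}(x)$ be the probability that $(x,f,g)$ is assigned to $Q$. Then $\sum_{Q} \phi_{Q} = 1$ on $E$. Each conditioned measure is at most $\nu_{i}/\lambda$. Hence (1), (2) for $f$, (2) for $g$, and (3) give, by Fubini's theorem,
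\[ \int_{E} \phi_{Q} \lesssim \min\left\{\sigma^{3}, \ \frac{\epsilon\sigma\, m_{1}(Q)}{\lambda}, \ \frac{\epsilon\sigma\, m_{2}(Q)}{\lambda}, \ \frac{\epsilon^{2}m_{1}(Q)m_{2}(Q)}{\sigma\lambda^{2}}\right\}. \]
With $N = \epsilon/(\lambda\sigma^{2})$, the right hand side equals $\sigma^{3}\min\{1,Nm_{1}(Q)\}\min\{1,Nm_{2}(Q)\}$. By Corollary \ref{c:weights}, its sum over all $\sigma$-cells is $\lesssim \sigma^{3}N^{3/2} = (\epsilon/\lambda)^{3/2}$. It remains to sum over $\sigma$. \end{proof}

\subsection{Removing the separation} Two dyadic cubes of equal side are \emph{adjacent} if their closures meet. They form a \emph{Whitney pair} if they are not adjacent, but their parents are. Each cube belongs to $O(1)$ Whitney pairs.

\begin{proof}[Proof of Theorem \ref{parabolas}] We may assume that $M > 72J$, since otherwise the bound is trivial. Put $\lambda = M\epsilon/(72J) > \epsilon$. For $x \in [-1,1] \times \R$, let $\nu_{x}$ be the restriction of $\nu$ to the polynomials passing through $x$, and let $F(x) = \nu_{x}(\calP)$. Call a dyadic cube $B$ \emph{heavy at $x$} if $\nu_{x}(B) \geq \lambda$. No cube of side $\epsilon$ is heavy.

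We claim that if $F(x) \geq M\epsilon$, then some Whitney pair of side $r \in [\epsilon,\tfrac{1}{2}]$ consists of two cubes heavy at $x$. Suppose not. The unit cubes meeting $\spt \nu$ are pairwise adjacent, and the parent of a heavy cube is heavy. By induction, the heavy cubes of each side $2^{-j}$, $0 \leq j \leq J$, are pairwise adjacent, so there are at most $8$ of them. Thus $\spt \nu$ is covered by at most $8 + 64J$ cubes which are not heavy, namely unit cubes and children of heavy cubes. This gives $F(x) < 72J\lambda = M\epsilon$, and proves the claim.

Fix a Whitney pair $B_{1},B_{2}$ of side $r$, both of positive measure, and let $m = \nu(B_{1}) + \nu(B_{2}) \leq 2r$. The two cubes lie in a cube of side $4r$, with centre $f_{0}$ say. The map $f \mapsto (f - f_{0})/r$ sends them to separated sets, and the corresponding map $(a,y) \mapsto (a,(y - f_{0}(a))/r)$ divides areas by $r$. Apply Proposition \ref{p:area} to the images of the measures $\nu|_{B_{i}}/\nu(B_{i})$, with $\epsilon/r$ and $\lambda/m$ in place of $\epsilon$ and $\lambda$. It shows that the points at which both cubes are heavy fill an area
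\[ \lesssim rJ\Big(\frac{\epsilon m}{r\lambda}\Big)^{3/2} \lesssim J\Big(\frac{\epsilon}{\lambda}\Big)^{3/2}m. \]
Summing over the Whitney pairs of each of the $J$ sizes, we obtain
\[ |\{F \geq M\epsilon\}| \lesssim J^{2}(\epsilon/\lambda)^{3/2}\nu(\calP) \lesssim J^{4}M^{-3/2}\nu(\calP). \]
The same holds with $2^{k}M$ in place of $M$ for every $k \geq 0$, so
\[ \int_{\{F \geq M\epsilon\}} F \lesssim \epsilon J^{4}M^{-1/2}\nu(\calP). \]
If $(f,a)$ is $M$-crowded and $|y - f(a)| \leq \epsilon/2$, then $f$ passes through $(a,y)$ and $F(a,y) \geq M\epsilon$. By Fubini's theorem, the last integral is therefore at least $\epsilon$ times the measure of the $M$-crowded pairs. \end{proof}

\section{Proof of Theorem \ref{planes}}\label{s:planes}

The only Fourier analysis in the paper is the following lemma.

\begin{lemma}\label{l:fourier} Let $\psi \colon \R \to \R$ and $g \colon \R^{3} \to \R$ be bounded and compactly supported, with $\int \psi = 0$. Then
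\[ \Big| \iint \psi(\tau(p,q))g(p)g(q) \, dp \, dq \Big| \lesssim \|g\|_{L^{2}}^{2}\int |x\psi(x)| \, dx. \]
\end{lemma}

\begin{proof} Let $g_{\lambda}(z) = \int e^{2\pi i\lambda t}g(z,t) \, dt$. By Plancherel's theorem in the $t$-variable, the double integral equals
\[ \int_{\R} \widehat{\psi}(\lambda) \iint e^{\pi i\lambda\omega(z,\zeta)}g_{\lambda}(z)\overline{g_{\lambda}(\zeta)} \, d\zeta \, dz \, d\lambda. \]
The $\zeta$-integral is the planar Fourier transform of $\overline{g_{\lambda}}$ at the point $-i\lambda z/2$. By Cauchy-Schwarz and Plancherel, the inner double integral therefore has modulus at most $2|\lambda|^{-1}\|g_{\lambda}\|_{L^{2}}^{2}$. Since $\widehat{\psi}(0) = 0$, we have $|\widehat{\psi}(\lambda)| \lesssim |\lambda|\int |x\psi(x)| \, dx$. Finally, $\int \|g_{\lambda}\|_{L^{2}}^{2} \, d\lambda = \|g\|_{L^{2}}^{2}$. \end{proof}

\begin{proof}[Proof of Theorem \ref{planes}] Dilating $\mu$ by $1/r$ and multiplying it by $r^{-s}$ preserves the Frostman condition, and reduces the claim to the case $r = 1$. The columns $\{p : |z_{p} - k| \leq 2\}$, $k \in \Z + i\Z$, have bounded overlap, and any pair with $|z_{p} - z_{q}| \leq 1$ lies in one of them. By left translation, we may thus assume that $\mu \neq 0$ is supported in $\{p : |z_{p}| \leq 2\}$. It now suffices to prove that
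\[ \mathcal{I}(h) := (\mu \times \mu)\{(p,q) : |\tau(p,q)| \leq h\} \lesssim_{s} (h^{s - 2} + h)\,\mu(\He). \]
For $h \geq 1$, this follows from \eqref{cyl}.

Let $h < 1$, and let $g$ be the Euclidean convolution of $\mu$ with the uniform probability density on the Euclidean ball of radius $h$ about the origin. Two points of $\spt \mu$ in a common Euclidean $h$-ball satisfy $|z_{p} - z_{q}| \leq 2h$ and $|\tau(p,q)| \leq 4h$. By \eqref{cyl}, such a ball has measure $\lesssim h^{s - 1}$. Hence
\[ \|g\|_{L^{2}}^{2} \leq \|g\|_{L^{\infty}}\|g\|_{L^{1}} \lesssim h^{s - 4}\mu(\He). \]
For a constant $N \geq 1$ to be chosen, let $\psi = \mathbf{1}_{[-6h,6h]} - N^{-1}\mathbf{1}_{[-6Nh,6Nh]}$. Then $\int \psi = 0$ and $\int |x\psi(x)| \, dx \lesssim Nh^{2}$. Moving two points of $\spt \mu$ by Euclidean distance at most $h$ changes $\tau$ by at most $5h$. Using this twice, and then Lemma \ref{l:fourier}, we get
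\begin{align*} \mathcal{I}(h) &\leq \iint_{|\tau(p,q)| \leq 6h} g(p)g(q) \, dp \, dq \\
&\leq \iint \psi(\tau(p,q))g(p)g(q) \, dp \, dq + N^{-1}\mathcal{I}(11Nh) \\
&\leq CNh^{s - 2}\mu(\He) + N^{-1}\mathcal{I}(11Nh), \end{align*}
with $C$ absolute. In terms of $\Phi(h) = h^{2 - s}\mathcal{I}(h)/\mu(\He)$, this implies
\[ \Phi(h) \leq CN + 11N^{s - 3}\Phi(11Nh), \qquad 0 < h < 1. \]
Since $s < 3$, we can fix $N = N(s)$ with $11N^{s - 3} \leq \tfrac{1}{2}$. We already know that $\Phi \lesssim_{s} 1$ on $[1,11N]$, so iteration gives $\Phi \lesssim_{s} 1$ on $(0,1)$. \end{proof}

\section{Proof of Theorem \ref{main}}\label{s:main}

\subsection{Localisation} We may assume that $\Hd K > 0$. Fix $0 < s < \min\{\Hd K,3\}$. It suffices to show that $\Hd \pi_{e}(K) \geq s$ for almost every $e$. Let $\mu$ be a non-zero $s$-Frostman measure supported in $K$. Every $\pi_{e}$ fixes the $t$-axis pointwise, so we are done if $\spt \mu$ lies on this axis. Otherwise, fix $(z_{0},t_{0}) \in \spt \mu$ with $z_{0} \neq 0$.

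Only two directions are orthogonal to $z_{0}$. It is enough to prove the claim for almost every $e$ in some neighbourhood of each of the other directions $e_{0}$. After a rotation about the $t$-axis, we may assume that $e_{0} = 1$, so that $\operatorname{Re} z_{0} \neq 0$. Restrict $\mu$ to a small closed ball about $(z_{0},t_{0})$, and let $I \subset [-\pi/4,\pi/4]$ be a short interval centred at $0$. We can arrange that $0 < \mu(\He) \leq 1$, and that for some $c > 0$,
\begin{equation}\label{local} |u_{p} + u_{q}| \geq c \quad \text{and} \quad \|f_{p} - f_{q}\| \leq 1, \qquad p,q \in \spt \mu, \ \theta \in I. \end{equation}
From now on, $p$ and $q$ range over $\spt \mu$, and constants may depend on $s$, $c$, and $\sup_{p} |z_{p}|$.

Fix $\eta \in (0,s)$, and let $\delta = 2^{-j}$ with $j \geq 1$. Write
\[ \mu\{q : d_{\He}(\pi_{\theta}(p),\pi_{\theta}(q)) \leq \delta\} = \mathrm{Far}(p,\theta) + \mathrm{Near}(p,\theta), \]
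where the first term accounts for the points with $|z_{p} - z_{q}| > C_{0}\delta$, and the second for the rest. The constant $C_{0} \geq 2$ is chosen next.

\subsection{Far pairs} Let $|z_{p} - z_{q}| > C_{0}\delta$, and let $\Theta(p,q)$ be the set of $\theta \in I$ with $d_{\He}(\pi_{\theta}(p),\pi_{\theta}(q)) \leq \delta$. For such $\theta$, \eqref{close} gives $|v_{p} - v_{q}| \leq \delta$, and hence $|u_{p} - u_{q}| \geq |z_{p} - z_{q}|/2$. If $C_{0}$ is large enough, then \eqref{derId} and \eqref{local} show that
\[ |\partial_{\theta}(\rho_{p} - \rho_{q})| \gtrsim |z_{p} - z_{q}| \quad \text{on } \Theta(p,q). \]
The function $\rho_{p} - \rho_{q}$ is a trigonometric polynomial of degree at most $2$, and its modulus is at most $\delta^{2}$ on $\Theta(p,q)$. By \eqref{sublevel},
\[ |\Theta(p,q)| \lesssim \delta^{2}/|z_{p} - z_{q}|. \]
Moreover, by \eqref{close} and \eqref{tauId}, the set $\Theta(p,q)$ is empty unless $|\tau(p,q)| \lesssim \delta$. We sort the pairs by the dyadic size $r$ of $|z_{p} - z_{q}|$, and apply Theorem \ref{planes} with $h \sim \delta$:
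\begin{align*} \int_{I}\int \mathrm{Far}(p,\theta) \, d\mu(p) \, d\theta &\lesssim \sum_{\delta \leq r \lesssim 1} \frac{\delta^{2}}{r}\big(r^{4 - s}\delta^{s - 2} + r^{s - 2}\delta\big) \\
&= \delta^{s}\sum_{\delta \leq r \lesssim 1} \big(r^{3 - s} + (\delta/r)^{3 - s}\big) \lesssim \delta^{s}. \end{align*}
By Chebyshev's inequality,
\begin{equation}\label{far} (\mu \times \Leb|_{I})\{\mathrm{Far} \geq \delta^{s - \eta}\} \lesssim \delta^{\eta}. \end{equation}

\begin{remark} For $s \leq 2$, the elementary bound \eqref{cyl} can replace Theorem \ref{planes} in this computation. So the cases $\Hd K \leq 2$ do not need Section \ref{s:planes}. \end{remark}

\subsection{Near pairs} Tile $\C$ by squares $S$ of side $\delta$. Let $\mu_{S}$ be the restriction of $\mu$ to the column $\{p : \dist(z_{p},S) \leq C_{0}\delta\}$, so that $\sum_{S} \mu_{S}(\He) \lesssim 1$. Let $\nu_{S}$ be the image of $\mu_{S}$ under the map $p \mapsto f_{p}$ defined in \eqref{fp}. By \eqref{local}, its support has diameter at most $1$.

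Suppose that $p,q \in \spt \mu_{S}$ and $\|f_{p} - f_{q}\| \leq r$. The coefficients in \eqref{fp} show that $|t_{p} - t_{q}| + |z_{p}^{2} - z_{q}^{2}| \lesssim r$. Since $|z_{p} + z_{q}| \geq c$ by \eqref{local}, it follows that $|z_{p} - z_{q}| \lesssim r$, and therefore $|\tau(p,q)| \lesssim r$. We also have $|z_{p} - z_{q}| \lesssim \delta$. Thus \eqref{cyl} gives, for every cube $B \subset \calP$ of side $r \geq \delta^{2}$,
\[ \nu_{S}(B) \lesssim \delta^{s}(1 + r/\delta^{2}) \lesssim \delta^{s - 2}r. \]
So $\nu_{S}/A$ satisfies the hypotheses of Theorem \ref{parabolas} with $\epsilon = \delta^{2}$, for some $A \sim \delta^{s - 2}$ independent of $S$.

Let $M = \delta^{s - \eta}/(A\epsilon) \sim \delta^{-\eta}$. If $\theta \in I$, $a = \tan \theta$, and $d_{\He}(\pi_{\theta}(p),\pi_{\theta}(q)) \leq \delta$, then $|f_{p}(a) - f_{q}(a)| \leq \epsilon/2$ by \eqref{close} and \eqref{fp}. Hence, if $z_{p} \in S$ and $\mathrm{Near}(p,\theta) \geq \delta^{s - \eta}$, then $(f_{p},a)$ is $M$-crowded for $\nu_{S}/A$. Since $d\theta \leq da$, Theorem \ref{parabolas} shows that these pairs $(p,\theta)$ have $(\mu \times \Leb)$-measure $\lesssim j^{4}\delta^{\eta/2}\mu_{S}(\He)$. Summing over $S$ gives
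\begin{equation}\label{near} (\mu \times \Leb|_{I})\{\mathrm{Near} \geq \delta^{s - \eta}\} \lesssim j^{4}\delta^{\eta/2}. \end{equation}

\subsection{Conclusion of the proof} The bounds \eqref{far} and \eqref{near} are summable over $\delta = 2^{-j}$. By the Borel-Cantelli lemma and Fubini's theorem, almost every $\theta \in I$ has the following property: for $\mu$ almost every $p$,
\[ (\pi_{\theta\sharp}\mu)\big(B_{\He}(\pi_{\theta}(p),2^{-j})\big) \leq 2 \cdot 2^{-j(s - \eta)} \quad \text{for all large } j. \]
The measure $\pi_{\theta\sharp}\mu$ is non-zero and supported in $\pi_{\theta}(K)$, so the mass distribution principle gives $\Hd \pi_{\theta}(K) \geq s - \eta$. Letting $\eta \to 0$ along a sequence, we obtain $\Hd \pi_{\theta}(K) \geq s$ for almost every $\theta \in I$. This proves Theorem \ref{main}. \qed

\end{document}
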